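\documentclass{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\m}{\mathsf{m}}

\title[Fick's law for the planar Lorentz model]{Fick's law for the planar Lorentz model in the whole low density regime and at small fixed density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the Lorentz gas with Poisson distributed hard disks of radius $\ep$ in a slab between two mass reservoirs. Basile, Nota, Pezzotti and Pulvirenti derived the linear profile and Fick's law when the mean free path vanishes more slowly than $\ep^{1/12}$. We prove both whenever the mean free path and the area fraction of the disks tend to zero, with no relation between the two rates. We also prove them in the hydrodynamic limit at every sufficiently small fixed area fraction.
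\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A basic question of nonequilibrium statistical mechanics is whether a mechanical system placed between two reservoirs obeys the phenomenological laws of transport. For the transport of mass the natural test case is the Lorentz gas, in which independent particles are reflected by fixed random obstacles.

We consider a slab of width $L$ in the plane, filled with Poisson distributed disks of radius $\ep$ and intensity $\mu_\ep=\ep^{-1}\eta_\ep\mu$. Particles enter from the two sides with densities $\rho_1$ and $\rho_2$. The mean free path is of order $1/\eta_\ep$ and the area fraction is of order $\ep\eta_\ep$. If $\eta_\ep\to\infty$, the stationary current $J$ and density $\varrho$ should satisfy Fick's law
\begin{equation}\label{FL}
J\approx-D\nabla\varrho .
\end{equation}

Basile, Nota, Pezzotti and Pulvirenti \cite{BNPP} derived \eqref{FL} under the condition $\ep^{1/2}\eta_\ep^6\to0$, and described the case of fixed density as open. Nota \cite{N} treated a weak coupling regime, and the slab had been studied in the kinetic limit by Lebowitz and Spohn \cite{LS}. These works compare the motion with a Markov process, following Gallavotti \cite{G}; see also \cite{S,BBS}.

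For the time dependent problem this comparison was pushed further in three dimensions by Lutsko and T\'oth \cite{LT} and by Matthies and Winter \cite{MW}. According to \cite{LT}, in the plane it holds for $o(r^{-1}|\log r|^{-1})$ collisions, where $r\sim\ep\eta_\ep$. A crossing of the slab takes about $\eta_\ep^2$ collisions, so this route stops near $\eta_\ep=\ep^{-1/3}$. Elboim, Gloria and Hern\'andez \cite{EGH} reached all polynomial times for a lattice model in dimension at least four. At fixed density diffusion is known for periodic obstacles \cite{BS}; for the random case see the survey \cite{DL}.

In this paper we prove \eqref{FL} assuming only that $\eta_\ep\to\infty$ and $\ep\eta_\ep\to0$. We also prove it when $\ep\eta_\ep$ is a small constant.

In these regimes recollisions cannot be neglected. We keep the configuration frozen and use the instability of the motion instead. On each trajectory we select some collisions, called cuts, at which the particle is sent almost backwards and at which past and future are exactly independent, given the disk. The disks visited at the cuts form a reversible Markov chain, and the current is the conductance of an electrical network. The cuts come from a representation by random memory lengths, an idea of Comets, Fern\'andez and Ferrari \cite{CFF} adapted to general weights by Ott and Velenik \cite{OV}. We use a version that is symmetric under time reversal.

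The main difficulty is to show that long stretches without cuts are rare. This calls for a growth lemma for wave fronts \cite{CM}. Overlapping disks create corners, for which De Simoi and T\'oth \cite{DT} proved an expansion estimate on a fixed table. We need bounds that are quantitative in the geometry, and we get them from the conservation of area.

Section \ref{sec:model} contains the statements. In Section \ref{sec:proofs} they are reduced to four propositions. Section \ref{sec:fronts} collects the geometric tools, Section \ref{sec:markov} constructs the cuts, and Section \ref{sec:long} bounds the distance between them.

\section{The model and main results}\label{sec:model}

Let $\Lambda=(0,L)\times\R$. The obstacles are disks of radius $\ep$, possibly overlapping, whose centers form a Poisson process of intensity $\mu_\ep=\ep^{-1}\eta_\ep\mu$, with $\mu>0$ fixed. In \cite{BNPP} only the centers lying in $\Lambda$ are kept; we call this the \emph{restricted} model. In the \emph{unrestricted} model the centers fill the plane, so that the slab is cut out of an infinite medium. Both models are allowed unless we say otherwise.

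Particles have unit speed and are reflected elastically. We write $dv$ for the uniform probability on the circle $S_1$. For a given configuration let $f(x,v)$ be $\rho_1$ if the backward trajectory of $(x,v)$ leaves $\Lambda$ on the left, and $\rho_2$ if it leaves on the right. Let $f(x,v)=0$ if $x$ is covered or the trajectory never leaves. This is the stationary state reached from an empty slab. We set
\[
f^S_\ep=\EE f,\qquad \varrho^S_\ep=\int f^S_\ep\,dv,\qquad J^S_\ep=\eta_\ep\int v f^S_\ep\,dv .
\]
These functions depend on $x$ only through $x_1$. The linear profile is
\[
\varrho^S(x)=\frac{\rho_1(L-x_1)+\rho_2x_1}{L}.
\]

\begin{theorem}\label{th:1}
Suppose that $\eta_\ep\to\infty$ and $\ep\eta_\ep\to0$. Then $f^S_\ep\to\varrho^S$ in $L^2((0,L)\times S_1)$. The current $J^S_\ep$ does not depend on $x$, and
\[
J^S_\ep\to-D\nabla\varrho^S,\qquad D=\frac3{16\mu}.
\]
In particular $J^S_\ep+D\nabla\varrho^S_\ep\to0$ in $\mathcal D'(0,L)$.
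\end{theorem}

The constant $D$ is the Green--Kubo coefficient of the linear Boltzmann equation, as in \cite{BNPP}.

\begin{theorem}[Fixed density]\label{th:2}
There is $\varphi_0>0$ with the following property. Consider the unrestricted model with $\mu_\ep\ep^2=\varphi\in(0,\varphi_0)$ fixed. There are constants $\theta(\varphi)$ and $D(\varphi)$ in $(0,\infty)$ such that, as $\ep\to0$,
\[
f^S_\ep\to\theta(\varphi)\varrho^S\ \text{ in }L^2((0,L)\times S_1),\qquad J^S_\ep\to-D(\varphi)\nabla\big(\theta(\varphi)\varrho^S\big).
\]
Moreover $\theta(\varphi)\to1$ and $D(\varphi)\to D$ as $\varphi\to0$.
\end{theorem}

Here $\theta(\varphi)$ is the fraction of phase space that the injected particles can reach. We do not treat larger densities or higher dimensions.

\begin{remark*}[The stationary state]
Any other stationary state of the same configuration differs from $f$ only on trajectories that never reach the boundary. Such trajectories exist, because disks can enclose cavities. In the regime of Theorem \ref{th:1} we show that they have vanishing probability, so all uniformly bounded stationary states have the same limiting profile. In \cite{BNPP} the stationary solution is built by iterating the averaged flow over a time step $\eta_\ep$, which amounts to drawing a new configuration after each step. Here the configuration is never renewed.
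\end{remark*}

From now on the unit of length is the mean free path $1/(2\mu\eta_\ep)$. The disks have radius $r=2\mu\ep\eta_\ep$ and intensity $1/(2r)$, and $\Lambda=(0,W)\times\R$ with $W=2\mu\eta_\ep L$. The two theorems correspond to
\begin{itemize}
\item[(i)] $r\to0$ and $W\to\infty$;
\item[(ii)] $r$ small and fixed and $W\to\infty$, in the unrestricted model.
\end{itemize}

Let $d\nu=(2\pi)^{-1}\cos\phi\,ds\,d\phi$ be the invariant flux measure on a curve, where $s$ is arc length and $\phi$ is the angle with the normal. Let $\T$ be the expected flux, per unit height, of the trajectories that enter on the left and leave on the right. Let $P(x_1,v)$ be the probability that $x$ is not covered and the forward trajectory of $(x,v)$ leaves $\Lambda$. Define $P_2(x_1,v)$ in the same way for an exit on the right.

\begin{theorem}\label{th:3}
In regime {\rm(i)}, $W\T\to3/8$. In regime {\rm(ii)}, $W\T$ converges to some $D_r\in(0,\infty)$. In both regimes
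\[
\frac1W\int_0^W\!\!\int\Big(|P-\theta|+\Big|P_2-\theta\frac{x_1}W\Big|\Big)\,dv\,dx_1\to0,
\]
where $\theta=1$ in {\rm(i)} and $\theta=\theta_r$ is a constant in {\rm(ii)}.
\end{theorem}

Theorems \ref{th:1} and \ref{th:2} follow. Indeed, $f^S_\ep(x,-v)=\rho_1P+(\rho_2-\rho_1)P_2$, and this function is bounded. The vertical current vanishes by symmetry. Only crossing trajectories contribute to the net flux through a vertical line, and time reversal exchanges the two kinds of crossings. So the horizontal current is
\[
-\eta_\ep(\rho_2-\rho_1)\T=-\frac{W\T}{2\mu}\,\frac{\rho_2-\rho_1}{L}.
\]
Finally, $W$ may grow arbitrarily fast in (i). Hence $D_r\to3/8$ and $\theta_r\to1$ as $r\to0$, and we take $D(\varphi)=D_r/(2\mu\theta_r)$ with $r=2\varphi$.

\section{Proofs}\label{sec:proofs}

Throughout, $r$ is smaller than an absolute constant and $W\ge1$. The constants $c,C>0$ do not depend on $r$ or $W$. We identify a disk with its center. The collisions with one disk have $\nu$-measure at most $2r$.

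We write $\langle\cdot\rangle$ for the expectation of a sum or integral per unit height. All our constructions commute with integer vertical translations, so it does not matter which point of an object is used to define its height. The collisions in $\Lambda$ have finite measure per unit height. Therefore almost every trajectory that meets $\partial\Lambda$ in one time direction also meets it in the other, after finitely many collisions. We call such a trajectory \emph{complete}.

We use the following two results.
\begin{itemize}
\item[(G)] As $r\to0$, the trajectory issued from a given point, or from a collision, converges in law on bounded time intervals, together with its collision times, to the random flight. This process has independent exponential flights of mean one and independent uniform impact parameters \cite{G,S}.
\item[(P)] A square integrable function $X$ of a Poisson process of intensity $\iota$ satisfies $\operatorname{Var}X\le\iota\int\EE(D_yX)^2dy$, where $D_yX$ is the change caused by adding the point $y$ \cite[Chapter 18]{LP}.
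\end{itemize}

\begin{proposition}\label{pr:cuts}
Using auxiliary randomness, one can select some collisions of each complete trajectory, called cuts, so that the following holds for almost every configuration.
\begin{itemize}
\item[(a)] The selection is invariant under time reversal.
\item[(b)] Condition on a cut on the disk $a$, on the entry point, and on the earlier disks and cuts. Then the law under $\nu$ of the later disks, the later cuts and the exit point depends only on $a$.
\item[(c)] Cuts can also be selected on the trajectories that leave $\Lambda$ after starting from a vertical line with a fixed velocity (a plane wave). Property {\rm(b)} holds for them with the same law.
\end{itemize}
\end{proposition}

The \emph{nodes} of a complete trajectory are its entry point, the disks of its cuts and its exit point. An \emph{excursion} $e$ is the part between two consecutive nodes, and $|e|$ is the distance between their abscissas. The symbol $\sum_e$ denotes the sum over the excursions, integrated over the trajectories and the auxiliary randomness.

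\begin{proposition}\label{pr:tail}
For all $d\ge1$ we have $\langle\sum_e\mathbf 1(|e|>d)\rangle\le CWd^{-4}$.
\end{proposition}

In Section \ref{sec:boxes} we tile the plane with boxes $Q$ of a fixed size and define a random set $\Cl$ of boxes. Each box of $\Cl$ contains at most $C/r$ centers, and a given box belongs to $\Cl$ with probability tending to one as $r\to0$. We also define a set $\V$ of disks centered in boxes of $\Cl$. Both sets depend only on the configuration.

\begin{proposition}\label{pr:early}
Choose $(x,v)$ uniformly in $(0,W)\times(0,1)\times S_1$ and use the cuts of its plane wave. Let $A_K$ be the event that the trajectory leaves $\Lambda$ but has no cut on a disk of $\V$ within time $K$ and $K$ collisions. In both regimes
\[
\lim_{K\to\infty}\limsup\PP(A_K)=0 .
\]
In regime {\rm(i)} the probability of leaving $\Lambda$ tends to one. The same holds for a collision chosen according to the normalized measure $\langle\nu\rangle$, with the cuts of its complete trajectory.
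\end{proposition}

We consider bounded random functions $F$ on the nodes which are constant on each side of $\Lambda$ and commute with integer vertical translations. With $\Delta F$ the increment along an excursion, put
\[
\En(F,G)=\tfrac12\Big\langle\sum_e\Delta F\,\Delta G\Big\rangle,\qquad\En(F)=\En(F,F).
\]

\begin{proposition}\label{pr:poinc}
For each such $F$ there is a function $H$ on the boxes, equal to the boundary values of $F$ to the left and to the right of $\Lambda$, such that
\[
\Big\langle\sum_Q|\nabla H(Q)|^{3/2}+r\sum_{a\in\V}|F(a)-H(Q_a)|^{3/2}\Big\rangle^{2/3}\le CW^{-1/3}\sqrt{W\En(F)} .
\]
Here $\nabla$ is the discrete gradient and $Q_a$ is the box containing $a$.
\end{proposition}

The rest of this section proves Theorem \ref{th:3}.

\subsection{The upper bound}
Let $h(a)$ be the probability of leaving on the right after a cut on $a$. Set $h=0$ on the left boundary and $h=1$ on the right one. By time reversal, $\En(h,G)=-\langle\sum_eG(\text{first node of }e)\,\Delta h\rangle$. The excursions starting from a given disk contribute zero, by Proposition \ref{pr:cuts}(b). Those starting on the left have total increment $\T$, and those starting on the right have total increment $-\T$. Hence $\En(h,G)=\T\,(G_{\rm right}-G_{\rm left})$. For every $g$ with boundary values $0$ and $1$ it follows that
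\begin{equation}\label{dir}
\En(h)=\T,\qquad\En(g)=\T+\En(g-h).
\end{equation}

Let $\tilde\T(w)$ be the value of $\T$ for the unrestricted slab of width $w$. Fix $w\ge2$. For $0<s<W-w$ let $h_s$ be the probability that the chain of nodes reaches $\{x_1\ge s+w\}$ before $\{x_1\le s\}$. The computation above shows that $\En(h_s)$ is the flux of the passages of the chain from one of these sets to the other. Each passage contains a crossing of the strip $s+\frac12<x_1<s+w-\frac12$. Thus $\En(h_s)\le\tilde\T(w-1)$.

Put $g=(W-w)^{-1}\int_0^{W-w}h_s\,ds$. Then $|g-x_1/W|\le3w/W$ for large $W$. Along an excursion $e$, the increment $\Delta h_s$ vanishes for $s$ outside an interval of length $w+|e|$. If $|e|\le w^{2/3}$ we use the Cauchy--Schwarz inequality in $s$. Otherwise we use $|\Delta h_s|\le1$ and Proposition \ref{pr:tail}. In both regimes this gives
\begin{equation}\label{up}
\limsup W\T\le\limsup W\En(g)\le(w+w^{2/3})\limsup\tilde\T(w-1)+Cw^{-2/3}.
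\end{equation}

In regime (ii), \eqref{up} shows that $\limsup W\T$ is finite and at most $\liminf_ww\tilde\T(w)$. So $D_r=\lim W\T$ exists. It is positive, because Proposition \ref{pr:poinc} with $F=h$ gives $1\le C\langle\sum|\nabla H|\rangle\le C\sqrt{W\T}$.

In regime (i), $\tilde\T(w)$ converges by (G) to the flux $\T_0(w)$ of the random flight. A collision multiplies the mean velocity by $-1/3$, so the collision operator $\mathcal L$ satisfies $\mathcal Lv_1=-\frac43v_1$. Let $u$ solve $v_1\partial_1u=\mathcal Lu$ with incoming data $0$ and $1$. Then $\int v_1u\,dv=-\T_0$, and hence $\partial_1\int v_1^2u\,dv=\frac43\T_0$. Since $0\le\int v_1^2u\,dv\le\frac12$, we get $w\T_0(w)\le\frac38$. Letting $w\to\infty$ in \eqref{up} yields $\limsup W\T\le\frac38$.

\subsection{The lower bound in regime (i)}
Put $\xi=\sqrt{W\T}$, which is bounded, and let $H$ correspond to $F=h$. Fix integers $K$ and $n$.

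For a collision of a complete trajectory, let $U_0$ be the value of $h$ at the first node, at or after it, that lies in $\V$ or on the boundary. Let $U_n$ be the same quantity $n$ collisions later. The values of $h$ at these nodes form a martingale. The difference $U_n-U_0$ is the sum of the increments that begin at one of $n$ given collisions. Each increment is counted for at most $n$ initial collisions. The number of times two increments are counted together is known when the later one begins, so the cross terms vanish. Therefore
\begin{equation}\label{mart}
\Big\langle\int(U_n-U_0)^2d\nu\Big\rangle\le2n\T .
\end{equation}

In the whole plane, let $\m(Q,z)$ be the measure of the collisions on disks centered in $Q$ whose next $n$ flights have total length at most $n^2$ and end on a disk centered in $Q+z$. Adding a disk changes $\m$ by at most $Cnr$, by the invariance of $\nu$, and has no effect beyond distance $n^2+1$. So (P) gives $\operatorname{Var}\m\le C_nr$. All moments of $\m$ are bounded. By (G), $\m(Q,z)$ converges in every $L^q$, $q<\infty$, to the corresponding mass $\bar\m(z)$ of the random flight. The mean square displacement of the flight per step tends to $2+2\sum_{k\ge1}(-\frac13)^k=\frac32$. Hence
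\[
|Q|^{-1}\sum_z\bar\m(z)z_1^2=\tfrac34n+O(\sqrt n),\qquad\sum_z\bar\m(z)|z|^3\le Cn^{3/2}.
\]

Let $\mathcal G$ be the set of these collisions for which $Q$ lies in $\Lambda$ at distance more than $n^2+K+1$ from the boundary, $Q$ and $Q+z$ are in $\Cl$, the trajectory is complete, and $A_K$ occurs neither at the collision nor $n$ collisions later. Let $\m_{\mathcal G}\le\m$ be the corresponding masses. Below, $Q$ ranges over the boxes within distance $n^2+1$ of $\Lambda$. By Proposition \ref{pr:early},
\[
\limsup W^{-1}\Big\langle\sum_{Q,z}(\m-\m_{\mathcal G})\Big\rangle\le\epsilon_K,
\]
where $\epsilon_K\to0$ does not depend on $n$. Consider
\[
\Pi=\Big\langle\sum_{Q,z}\m_{\mathcal G}(Q,z)\,z_1\big(H(Q+z)-H(Q)\big)\Big\rangle .
\]
With $\bar\m$ in place of $\m_{\mathcal G}$, the sum over $Q$ telescopes and gives $\frac34n+O(\sqrt n)$. For the error we use $|\m_{\mathcal G}-\bar\m|\le|\m-\bar\m|+\min(\bar\m,\m-\m_{\mathcal G})$. By Proposition \ref{pr:poinc}, the $L^{3/2}$ norm of $H(\cdot+z)-H$ is at most $C|z|W^{-1/3}\xi$. H\"older's inequality, with the weights $\bar\m$ for the second term, gives
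\[
\Pi\ge\tfrac34n-C\sqrt n-Cn\epsilon_K^{1/3}\xi-o(1).
\]

Next replace $H(Q)$ by $U_0$ and $H(Q+z)$ by $U_n$ in $\Pi$. On $\mathcal G$ we have $U_0=h(a)$ for some $a\in\V$ within distance $K+1$ of $Q$. The collisions associated with a given $a$ have measure at most $2r(K+1)$. The same is true for $U_n$. By Proposition \ref{pr:poinc} and H\"older's inequality, the replacement costs at most $C_K\sqrt n\,\xi$. Then \eqref{mart} and the Cauchy--Schwarz inequality give
\[
\Pi\le\xi\sqrt{2n\big(\tfrac34n+C\sqrt n\big)}+C_K\sqrt n\,\xi+o(1).
\]
Divide by $n$, let $n\to\infty$ and then $K\to\infty$. We obtain $\frac34\le\sqrt{3/2}\,\liminf\xi$, that is, $\liminf W\T\ge\frac38$.

\subsection{The profile}
Let $F=h-g$. By \eqref{dir}, \eqref{up} and the convergence of $W\T$, we can make $\limsup W\En(F)$ arbitrarily small by taking $w$ large. The function $F$ vanishes on the boundary. Summing $\nabla H$ along rows in Proposition \ref{pr:poinc} gives
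\[
\Big\langle r\sum_{a\in\V}|F(a)|\Big\rangle\le CW\sqrt{W\En(F)} .
\]
For a trajectory of a plane wave let $a$ be the first node in $\V$ or on the boundary. By Proposition \ref{pr:cuts}(c), $P_2=\EE[h(a);\,\text{exit}]$. If the trajectory exits and $A_K$ fails, then $|h(a)-x_1/W|\le|F(a)|+(3w+K+1)/W$. The phase points that hit a given disk within time $K$ have measure at most $2rK$. Therefore
\[
\frac1W\int_0^W\!\!\int\Big|P_2-P\frac{x_1}W\Big|\,dv\,dx_1\le\PP(A_K)+CK\sqrt{W\En(F)}+o(1).
\]
We let $w\to\infty$ and then $K\to\infty$. It remains to find the limit of $P$. In regime (i) it is $1$, by Proposition \ref{pr:early}. In regime (ii), $P$ converges in the bulk to the probability $\theta_r$ that a point is not covered and its trajectory has unbounded abscissa. This proves Theorem \ref{th:3}. \hfill$\Box$

\section{The wave fronts}\label{sec:fronts}

In Sections \ref{sec:dist} and \ref{sec:corn} the unit of length is the radius. Clearances are always measured in this unit.

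\subsection{Distortion}\label{sec:dist}
A trajectory starting at $q_0$ hits disks $a_1,a_2,\dots$, which form its \emph{word}, at points $q_i$ and with angles $\phi_i$. Its $i$-th flight $[q_{i-1},q_i]$ has length $\tau_i$. A \emph{fan} is the family of the trajectories issued from one point, parametrized by the initial direction $x$. Let $Y$ and $\Theta$ be the derivatives in $x$ of the transversal position and of the direction, with the usual choice of signs \cite[Chapter 3]{CM}. Their values just after the $i$-th collision satisfy
\begin{equation}\label{jac}
Y_i=Y_{i-1}+\tau_i\Theta_{i-1},\qquad\Theta_i=\Theta_{i-1}+\frac{2Y_i}{\cos\phi_i},\qquad(Y_0,\Theta_0)=(0,1).
\end{equation}
Both are nondecreasing, and $Y_i\ge(1+2\tau_i)Y_{i-1}$. Moreover $|\partial_xq_i|=Y_i/\cos\phi_i\le\Theta_i/2$ and $|\partial_x\phi_i|\le\Theta_i$. If $(\tilde Y,\tilde\Theta)$ belongs to a fan running backwards along the same trajectory, then
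\begin{equation}\label{wr}
Y\tilde\Theta+\tilde Y\Theta\ \text{ is constant along the trajectory.}
\end{equation}

The \emph{clearance} $\delta_i$ is the least of the following numbers: $1$, $\cos\phi_i$, the distance from $q_i$ to the disks other than $a_i$, and the distance from the $i$-th flight to the disks other than $a_{i-1}$ and $a_i$. For the source we put $\delta_0=\cos\phi_0$. On the reversed trajectory, the clearance of the $i$-th collision is at least $\min(\delta_i,\delta_{i+1})$. Define
\[
\K_n=\sum_{i=0}^n\Theta_i/\delta_i .
\]

\begin{lemma}\label{le:dist}
The rays with $|x'-x|\le c/\K_n(x)$ hit the same first $n$ disks as $x$. Between $x$ and $x'$, the $\delta_i$ change by at most a factor $\exp(C\K_n(x)|x'-x|)$. So does every polynomial with nonnegative coefficients that has degree at most one in each $\tau_i$ and each $1/\cos\phi_i$. This includes $Y_i$ and $\Theta_i$.
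\end{lemma}

\begin{proof}
As long as the word is unchanged, $\delta_i$, $\tau_i$ and $\cos\phi_i$ vary at rate at most $\Theta_i$, and all three are at least $\delta_i$. So the logarithmic derivatives in question are at most $2\K_n$, and $|\partial_x\K_n|\le3\K_n^2$. Hence $\K_n$ at most doubles on the stated interval. The word can change only when a clearance vanishes.
\end{proof}

If we already know that a flight misses a certain disk on the whole interval, that disk may be ignored in its clearance.

In Section \ref{sec:markov} we also include in $\delta_i$ the distance from $q_i$ to $\partial\Lambda$. With either definition,
\begin{equation}\label{lin}
\big\langle\nu(\delta\le t)\big\rangle\le CWt,
\end{equation}
and in the whole plane the bound is $Ct$ per square mean free path. This is immediate for $\cos\phi$ and for the distance to $\partial\Lambda$. The other conditions require a center in a band of width $t$ around the flight or around $q_i$. By the Mecke formula this has weight at most $Crt(1+\tau_i)$. The integral of the flight length with respect to $\nu$ is at most the volume of phase space, and \eqref{lin} follows.

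\subsection{Tangencies and corners}\label{sec:corn}
A \emph{corner} is an intersection point of two circles. The configuration is \emph{$p$-generic} in a region if any two centers there satisfy $|a-b|\ge1/p$ and $\big||a-b|-2\big|\ge1/p$, and no three circles meet a ball of radius $1/p$.

A half-line is \emph{$t$-critical} for a corner $y$ if it meets $B(y,t)$. It is $t$-critical for a center $y$ if it is tangent, beyond its origin, to a circle about $y$ with radius in $[1-t,1+t]$. We denote by $Y^*$ the value of $Y$ where it leaves the ball, or at the point of tangency. The $i$-th \emph{ray} of a trajectory is the half-line that prolongs its $i$-th flight.

\begin{lemma}\label{le:crit}
{\rm(a)} In a $p$-generic region suppose that $\delta_i\le t\le c/p$. Then the $i$-th ray is $Cpt$-critical for a center or a corner within distance $3$ of the flight. This remains true if the ray is rotated about its origin by at most $t/(\tau_i+3)$.

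{\rm(b)} Consider a fan, or the family of the half-lines that leave a fixed circle tangentially in a given sense. Fix $a_1,\dots,a_{i-1}$ and $y$. Then $\int Y^*dx\le Ct$, the integral being over the trajectories with this word whose $i$-th ray is $t$-critical for $y$.
\end{lemma}

\begin{proof}
(a) Let $q$ lie on the circle $a$, at angle $\alpha$ from the direction of $b$, and within distance $Ct$ of the circle $b$. Then $d=|a-b|$ lies in $[1/p,2-1/p]$. We have $|q-b|^2-1=2d(\cos\alpha_0-\cos\alpha)$, where $\cos\alpha_0=d/2$ and $d\sin\alpha_0\ge c/p$. So $q$ is within $Cpt$ of a corner. This settles the cases where an end of the flight is within $Ct$ of another circle. In the remaining cases the ray is tangent to a circle of radius $1+O(t)$ about a center, before and after the rotation.

(b) Take two trajectories with the same word, and points $z_1,z_2$ on corresponding rays with directions $v_1,v_2$. Put $G=(v_1-v_2)\cdot(z_1-z_2)$. Initially $G=0$. Moving either point forward by $s$ adds $s(1-v_1\cdot v_2)$. A reflection at points with normals $n_1,n_2$ adds a nonnegative multiple of $1-n_1\cdot n_2$. So $G>0$ beyond the source. Consequently the two rays have no common point. They are not tangent to the same circle in the same sense either, since $G=0$ at two such points of tangency. Thus the exit point from $B(y,t)$, or the signed distance of the ray from $y$, is an injective function of $x$. It moves at speed at least $Y^*$, and the claim follows.
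\end{proof}

The next lemma is a simple case of the bounds on the number of collisions in \cite{BFK}.

\begin{lemma}\label{le:burst}
Suppose that at most three circles meet $B(y,t)$, and let $n_j$ be the unit vectors from their centers towards $y$. Suppose that $|n_j+n_k|\ge\beta\ge Ct$ for all $j,k$, and that $0$ is not in the convex hull of the $n_j$. Then a trajectory that stays in $B(y,t)$ has at most $C\beta^{-2}$ collisions.
\end{lemma}

\begin{proof}
The $n_j$ lie in an arc of length at most $\pi-\beta$. Every jump $\Delta v$ of the velocity has a component at least $c\beta|\Delta v|$ along the midpoint of this arc. So $\sum|\Delta v|\le C/\beta$.

Among four consecutive collisions some disk occurs twice. To come back to a disk left with normal $n$, the particle needs a collision with a normal $n'$ such that $n\cdot n'<0$. The angle between $n$ and $n'$ then lies between $\pi/2$ and $\pi-\beta/2$. Since $|\Delta v|=2|v\cdot n|$ at a collision, both $|v\cdot n|$ and $|v\cdot n'|$ are at most twice the sum of the four jumps. This sum is therefore at least $c\beta$.
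\end{proof}

In a $p$-generic region the lemma applies to every ball of radius $1/(10p)$, with $\beta=p^{-1/2}$. So there are at most $Cp^2$ collisions per unit time. By \eqref{jac},
\begin{equation}\label{double}
Y\text{ and }\Theta\text{ double within any }Cp^2\text{ consecutive collisions.}
\end{equation}

\subsection{Good boxes}\label{sec:boxes}
We return to the mean free path as the unit. The following definitions refer to the Poisson process in the whole plane, also in the restricted model. Let $\kappa=10^{-4}$ and tile the plane with square boxes of side $\kappa/1000$.

A disk is \emph{isolated} if no other center is within $r^{0.9}$ of its own. The segment from a point $x$ to a center $b$ is \emph{clean} if it stays at distance more than $3r$ from all other centers outside $B(x,r^{0.9})$. A box is \emph{good} if the following holds for every $x$ within $100\kappa$ of it. Every ball $U$ with radius in $[r^{0.06},\kappa/10]$, centered at a distance from $x$ in $[\kappa/2,20\kappa]$, contains at most $1.01|U|/(2r)$ centers, and at least $0.9|U|/(2r)$ of them are isolated and joined to $x$ by a clean segment.

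\begin{lemma}\label{le:good}
A box is bad with probability at most $\exp(-r^{-c})$.
\end{lemma}

\begin{proof}
It suffices to consider polynomially many pairs $(x,U)$, provided we use $4r$ and $B(x,r^{0.9}/2)$ in the definition of a clean segment and slightly better constants. The upper bound on the number of centers is a Poisson tail estimate.

For the lower bound cut $U$ into at least $cr^{-0.02}$ wedges with apex $x$ and opening $r^{0.08}$. Discard the two extreme wedges, and the centers within an angle $Cr^{0.1}$ of the sides. The counts in different wedges now depend on disjoint regions. A given center is isolated and cleanly joined with probability at least $e^{-100\kappa}-o(1)>0.98$. Truncate each count at twice the expected number of centers in its wedge and apply Hoeffding's inequality.
\end{proof}

Goodness has a finite range of dependence. By the Peierls argument the good boxes have a unique infinite cluster $\Cl$. The $*$-connected components of its complement, called holes, have diameters with exponential tails, and each is bordered by a circuit of $\Cl$. A box is \emph{inner} if it lies in $\Lambda$ at distance at least $10\kappa$ from the boundary. We let $\V$ be the set of the isolated disks centered in inner boxes of $\Cl$.

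\begin{lemma}\label{le:steer}
Let $I$ be an interval of a fan whose rays leave a disk $b_0$ in directions filling an angle $\sigma\in[r^{0.055},1]$, with $\Theta$ constant up to a bounded factor. Suppose that they miss the other disks centered within $r^{0.9}$ of $b_0$. Let $Q_0\ni b_0,Q_1,\dots,Q_N$ be a path of adjacent good boxes, and let $m\ge1$.

Then a fraction at least $c^{N+m}$ of $I$ makes, within $C(N+m)$ collisions, $m$ round trips along clean segments between isolated disks of $Q_N$ and of $Q_N+(0,\kappa)$. If the $Q_j$ are inner and $Q_N$ has a neighbor that is not, a fraction at least $c^{N+1}$ leaves $\Lambda$.
\end{lemma}

\begin{proof}
Using disjoint balls of radius $c\sigma$, we find $c\sigma/r$ isolated disks $b_1$ in the middle half of the sector, at distance between $\kappa$ and $2\kappa$ from $b_0$ and cleanly joined to it. Prescribe the rest of the itinerary by balls $U_2,\dots,U_n$ of a fixed small radius, with steps of length between $\kappa/2$ and $20\kappa$ and deflections of at least $1/10$. We keep them within $5\kappa$ of the path, except for a last ball outside $\Lambda$ in the second case. Each $U_j$ offers $c/r$ isolated disks $b_j$ cleanly joined to $b_{j-1}$.

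The disk $b_1$ is lit over its full width. A disk lit in this way reflects the rays in all directions except nearly forward ones, so it lights the next disk over its full width. Each collision of the word multiplies $\Theta$ by at most $C/r$. Hence each of the $\sigma(c/r)^n$ words is followed by a fraction at least $(cr)^n/\sigma$ of $I$.
\end{proof}

\section{The Markovian description}\label{sec:markov}

\subsection{Proof of Proposition \ref{pr:cuts}}
Let $V$ be the ball of radius $\kappa/100$ about $(0,\kappa)$. A collision with $a$ is a \emph{site} if the previous and the next disk are both centered in $a+V$. It takes place on the arc $\Gamma_a$ where the normal is within an angle $1/20$ of the upward vertical. The sites divide the word of a complete trajectory into \emph{blocks}. Consecutive blocks share the disk of their site, and the two terminal blocks include the entry and exit points. Any block ending at $a$ can formally be followed by any block starting at $a$, and this creates no further site. We call a formal sequence of blocks from boundary to boundary a \emph{chain}.

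\smallskip\noindent\emph{Positions.} For a block with endpoints $q,q'$, let $S(q,q')$ be the least length of a polygonal line from $q$ to $q'$ with one vertex in each intermediate closed disk, in the given order. The function $S$ is convex. Moving only the endpoints shows that it is also semiconcave near the sites, because the adjacent sides are longer than $\kappa/2$. So $\nabla S$ is $C$-Lipschitz there. We call the block \emph{real} at $(q,q')$ if a billiard trajectory in $\Lambda$ goes from $q$ to $q'$ with this word. By the law of reflection, such a trajectory is a minimizer.

Given consecutive blocks and their two outer endpoints, minimize the sum of the functions $S$ over the positions $q_i$ in the closed disks $a_i$ of the intermediate sites. The minimizer satisfies
\[
q_i=a_i+r\,\frac{u_i^-+u_i^+}{|u_i^-+u_i^+|}\in\Gamma_{a_i},
\]
where $-u_i^\pm$ are the gradients in $q_i$ of the two adjacent functions $S$. The right side is $Cr$-Lipschitz in $(q_{i-1},q_i,q_{i+1})$. So the solution is unique. A change of the outer endpoints within their arcs moves a site at distance $k$ from them by at most
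\begin{equation}\label{contr}
r\zeta^k,\qquad\text{where }\zeta=Cr .
\end{equation}
A chain is the word of a complete trajectory if and only if all its blocks are real at these positions.

\smallskip\noindent\emph{Weights.} For a real block $i$, let $K_i$ and $\alpha_i'$ be the values of $Y$ and of the curvature $\Theta/Y$ on arrival at its end, for the fan from its starting point. The reversed fan gives the same $K_i$, by \eqref{wr}, and a curvature $\alpha_i$. Suppose a front arrives at the initial site with curvature $B\in[0,2/\kappa]$. By \eqref{jac}, the block multiplies $Y$ by $K_i\chi_i$, and the front arrives at the next site with curvature $B^+$, where
\begin{equation}\label{ric}
\chi_i=B+\frac2{r\cos\phi}+\alpha_i,\qquad B^+=\alpha_i'-\frac1{K_i^2\chi_i}\in[0,2/\kappa].
\end{equation}
Note that $|\partial B^+/\partial B|\le Cr^2$. On a complete trajectory define $\chi_i$ with the fan from the entry point $x$. Define $\chi_i'$ in the same way at the final site of the block, with the reversed fan from the exit point $y$. Put
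\[
\psi_i=K_i^{-1}\chi_i^{-1/2}(\chi_i')^{-1/2}.
\]
At a boundary point the missing factor is replaced by $\cos\phi/\sqrt{2\pi}$. The final value of $Y$ is $\prod K_i\prod\chi_i=\prod K_i\prod\chi_i'$. So on the trajectories with a given word
\begin{equation}\label{prod}
d\nu=\frac{\cos\phi_x\cos\phi_y}{2\pi Y}\,dx\,dy=\prod_i\psi_i\;dx\,dy .
\end{equation}

\smallskip\noindent\emph{Marks.} In any chain, the \emph{window} of radius $k$ about block $i$ consists of the blocks $i-k,\dots,i+k$, as far as they exist. Choose points on the arcs of its extreme sites; they determine the other positions. If block $i$ fails to be real for some choice, put $\psi_i^k=0$. Otherwise let $\psi_i^k$ be the infimum of $\psi_i$ over all choices and over the following curvatures. In either direction, the curvature is arbitrary in $[0,2/\kappa]$ at an extreme site of the window and after a block that is not real, and it is propagated through the real blocks.

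The number $\psi_i^k$ depends only on the blocks of the window and is nondecreasing in $k$. On a complete trajectory it equals $\psi_i$ for large $k$. Any other chain has a block for which it vanishes for all $k$. Give each block a \emph{mark} $k_i\ge0$, and give the marked chain the weight
\[
\prod_i\big(\psi_i^{k_i}-\psi_i^{k_i-1}\big),\qquad\text{with }\psi_i^{-1}:=0 .
\]
The sum over the marks is \eqref{prod} for complete trajectories and zero for all other chains. Thus we may think of the marks as independent given the trajectory, with $\PP(k_i\le k)=\psi_i^k/\psi_i$.

A site is a \emph{cut} if there is no $i$ whose window of radius $k_i$ contains both blocks adjacent to it. The weight of a marked chain is then the product of the weights of its excursions, and excursions with matching disks can be joined freely. This gives (b). All the definitions are symmetric under reversal, which gives (a).

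For a plane wave with velocity $v$ only the first block changes. In $S$ the length of the first side is replaced by $v\cdot z_1$, where $z_1$ is the first vertex. The numbers $K_0$ and $\alpha_0'$ are computed from $(Y_0,\Theta_0)=(1,0)$. The product formula \eqref{prod} holds, by \eqref{wr}, up to a constant and without $dx$. This gives (c). \hfill$\Box$

\medskip
Let $q(a,b)=q(b,a)$ be the total weight of the excursions from $a$ to $b$. Let $Z_a$ be the total weight of the sequences of excursions from $a$ to the boundary. The cuts on $a$ have measure $Z_a^2$, and the excursions from $a$ to $b$ have measure $Z_aq(a,b)Z_b$. Moreover
\begin{equation}\label{Z}
Z_a^2\le2r,\qquad Z_a\ge\sum_bq(a,b)Z_b .
\end{equation}

\subsection{Runs}
A block $(a,b,a')$ is \emph{perfect} if its disks are isolated, its two segments are clean, and it stays at distance $\kappa$ from $\partial\Lambda$. It is real for all endpoints, and $\psi$ is always between $cr^2$ and $Cr^2$. So its mark is zero with probability at least a constant $c_0$. We attach to the perfect blocks independent coins with success probability $c_0$, coupled with the marks so that success implies a zero mark.

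An \emph{$m$-run} is a sequence of $2m$ consecutive perfect blocks with successful coins whose middle site is on a disk of $\V$. It is \emph{spoiled} if its middle site is not a cut. This includes the case of a trajectory that never leaves $\Lambda$.

\begin{lemma}\label{le:spoil}
For all $m\ge1$ we have $\langle\nu(\text{spoiled $m$-runs})\rangle\le CWr^{m/30}$.
\end{lemma}

\begin{proof}
Let $\Sigma_j$ be the sum of the inverse clearances of block $j$ in both orientations. A terminal block is oriented only away from the boundary. By \eqref{lin}, $\langle\int\Sigma^{1/2}d\nu\rangle\le CW$, where the integral is over all blocks.

Apply Lemma \ref{le:dist} to the fan from one endpoint of a block. We have $\K_n\le\Theta_n\Sigma_j$, and a site at the other end moves at speed at least $r\Theta_n/3$. We move the two endpoints one at a time. If they move by $rt$, with $t\le c/\Sigma_j$, the block stays real and $K_j,\alpha_j,\alpha_j'$ and the cosines change by a factor $1+O(t\Sigma_j)$. Together with \eqref{contr} and the contraction in \eqref{ric}, this gives
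\begin{equation}\label{marks}
\PP(k_i>k\mid\text{trajectory})\le C\zeta^{k/2}\sum_{|j-i|\le k/2}\Sigma_j .
\end{equation}

Call a run \emph{regular} if every block at distance $j\ge m$ from its middle site has $\Sigma\le\zeta^{-j/10}$. By Markov's inequality and the invariance of $\nu$, the other runs have measure at most $CW\zeta^{m/20}$. Consider a regular run on a complete trajectory. Its own blocks have mark zero. By \eqref{marks}, the window of a block at distance $j\ge m$ passes the middle site with probability at most $Cj\zeta^{j/2-3j/20}$. The sum over $j$ is at most $C\zeta^{m/4}$.

It remains to show that regular runs almost surely lie on complete trajectories. We use a form of Hopf's argument, and ignore the coins. Fix $N$. Let $\mathcal N$ be the set of the middle sites of regular runs that stay in $\Lambda$ forever and whose box is joined to a box that is not inner through at most $N$ good inner boxes. By Poincar\'e recurrence, modulo vertical translations, almost every point of $\mathcal N$ returns to $\mathcal N$ infinitely often.

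Consider the fan from such a point. Each block multiplies $\Theta$ by at least $1/\zeta$, if the constant in \eqref{contr} is large. So regularity gives $\K_n\le C\Theta_n$ at each return. By Lemmas \ref{le:dist} and \ref{le:steer}, the given direction lies in arbitrarily short intervals of which a fraction $c^{N+1}$ leaves $\Lambda$. It is not a density point of the trapped directions. Hence $\mathcal N$ is a null set.
\end{proof}

\subsection{Proof of Proposition \ref{pr:poinc}}
For an inner box $Q\in\Cl$ put $z_Q=\sum_{a\in\V\cap Q}Z_a^2$. By Lemma \ref{le:steer}, the $m$-runs with middle site in $Q$ have measure at least $c^m$. If $z_Q<c^m/2$, the spoiled ones have measure at least $c^m/2$. By Lemma \ref{le:spoil}, the expected number of such boxes per unit height is at most $CWc^{-m}r^{m/30}$. For small $r$ this gives
\begin{equation}\label{zmom}
\Big\langle\sum_Qz_Q^{-6}\Big\rangle\le CW .
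\end{equation}

On such a box let $H(Q)$ be the mean of $F$ over $\V\cap Q$. On the boxes that are not inner let $H$ be the boundary value on their side.

Let $Q'$ be an inner box of $\Cl$ equal or adjacent to $Q$, and take $a\in\V\cap Q$ and $a'\in\V\cap Q'$. By goodness there are $c/r$ disks $b$ for which $(a,b,a')$ is perfect. So $q(a,a')\ge cr$. By \eqref{Z}, both $Z_a$ and $Z_{a'}$ are at least $c\sqrt r\,z_Q$. The excursions from $a$ to $a'$ therefore have measure at least $cr^2z_Q^2$.

Suppose instead that $Q'$ is adjacent to $Q$ and not inner. Consider terminal blocks $(a,b,y)$, with $b\in a+V$ isolated and cleanly joined to $a$. Clean segments from $b$ to disks beyond the boundary provide $c/r$ disjoint intervals of length $cr$ for the exit point $y$. These blocks have $\psi^0\ge cr^{3/2}$. So the excursions from $a$ to the boundary have measure at least $c\sqrt r\,Z_a\ge crz_Q$.

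Let $\En_Q$ be the sum of $(\Delta F)^2$ over the excursions starting in $Q$. In both cases we have shown that
\[
|H(Q)-H(Q')|^2+r\sum_{a\in\V\cap Q}|F(a)-H(Q)|^2\le Cz_Q^{-2}\En_Q .
\]
On the inner boxes of a hole, give $H$ its value at some box of the bordering circuit. Each remaining gradient is at most the sum of the gradients along that circuit. Hence the bracket in the proposition is at most $\langle\sum_Qd_Qz_Q^{-3/2}\En_Q^{3/4}\rangle$. Here $Q$ ranges over the inner boxes of $\Cl$, and $d_Q$ is a polynomial in the diameters of the adjacent holes. H\"older's inequality and \eqref{zmom} bound this by $CW^{1/4}\En(F)^{3/4}$. \hfill$\Box$

\section{The control of the long excursions}\label{sec:long}

Until Section \ref{sec:end} we work in the whole plane. A run is now only required to have its middle site in a box of $\Cl$.

\subsection{Safe points}
Let $\gamma>0$ be a small absolute constant, chosen below, and let $\ell_0$ be the power of two nearest to $r^{-\gamma}$. A \emph{turn} of a word is an index $i$ with $a_{i-1}\ne a_{i+1}$. For dyadic $\ell\ge\ell_0$, a ball of radius $\ell$ is \emph{tame} if the following holds in it.
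\begin{itemize}
\item[(T1)] The configuration is $\ell^{100}$-generic, has at most $\ell^3/r$ centers, and leaves no free segment longer than $\ell^{0.01}$.
\item[(T2)] No $*$-connected set of bad boxes has diameter more than $\ell/4$.
\item[(T3)] With $s=\lceil\ell^{0.9}\rceil$, no trajectory makes $s$ turns in time $r/s$, unless it is enclosed in a cavity of diameter less than $r$.
\end{itemize}
A tame ball of radius $\ell_0$ is \emph{simple} if, in addition, all its boxes are good, no ball of radius $2r^{0.9}$ in it contains three centers, and no rectangle with sides $10r$ and $\ell_0$ contains more than $100\ell_0$ of its centers.

\begin{lemma}\label{le:tame}
The probability that some ball of radius $\ell$ centered in $B(0,\ell)$ is not tame is at most $C\ell^{-90}+Cr\ell^{-1/4}$. For $\ell=\ell_0$, the probability that some such ball is not simple is at most $C\ell_0^{-90}$.
\end{lemma}

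\begin{proof}
By the Mecke formula, genericity fails with probability $O(\ell^{-98})$, and three close centers occur with probability $O(\ell_0^2r^{0.6})$. Apart from (T3), the other conditions fail with probability at most $(\ell/r)^C\exp(-c\ell^{0.01})$.

Suppose that (T3) fails, and take the radius as the unit. One of the turns has two flights of total length at most $Cs^{-2}$. So three circles meet a ball $B(y,Cs^{-2})$, and the $s$ collisions take place in $B(y,1/s)$. Let $\beta=C_1s^{-1/2}$ with $C_1$ large. We claim that either a fourth circle meets $B(y,1/s)$, or two of the three normals satisfy $|n_j+n_k|<\beta$.

If not, Lemma \ref{le:burst} shows that $0$ is in the convex hull of the normals. Then for every unit vector $u$ some normal has $n_j\cdot u\le-c\beta$. So the three disks cover the circle of radius $c\beta/2$ about $y$. The trajectory is enclosed in a cavity, which was excluded.

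Now cover the region with $C\ell^2r^{-2}s^4$ cells of side $s^{-2}$. In a given cell the event of the claim has probability at most $C(rs^{-2})^3\beta$. The total is $C\ell^2rs^{-5/2}\le Cr\ell^{-1/4}$.
\end{proof}

A point $x$ is \emph{safe up to} $\ell_*\le\infty$ if $B(x,\ell_0)$ is simple and $B(x,\ell)$ is tame for all dyadic $\ell\in[\ell_0,\ell_*]$. Let $R$ be larger than an absolute constant. From now on $\ell_*$ is the least dyadic number that is at least $\max(\ell_0,\log^2R)$, and \emph{safe} means safe up to $\ell_*$.

\begin{lemma}\label{le:bar}
{\rm(a)} Almost surely, every unbounded trajectory hits infinitely often a disk that is safe up to $\infty$.

{\rm(b)} There is an event $G_R$ of probability at least $1-CR^{-4}$ on which the following holds in $B(0,2R)$. The configuration is $R^{100}$-generic, all safe points lie in $\Cl$, and every piece of trajectory of diameter $R^{1/3}$ hits a safe disk or is a free segment.
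\end{lemma}

\begin{proof}
We follow the recursion of Gou\'er\'e \cite{Go}. A trajectory that avoids the safe disks stays within distance $\ell_0$ of unsafe points, because every point of a flight longer than $\ell_0^{0.01}$ is unsafe.

Let $\ell=128^k\ell_0$, and consider the $\ell_0$-neighborhood of the points that are not safe up to $\min(\ell,\ell_*)$. Let $\pi(\ell)$ be the probability that it contains a path from $B(0,10\ell)$ to the complement of $B(0,20\ell)$. This event depends only on $B(0,30\ell)$. A crossing at scale $128\ell$ requires either a failure of tameness at a scale in $(\ell,128\ell]$, or two distant crossings at scale $\ell$. Hence
\[
\pi(128\ell)\le C\pi(\ell)^2+C\ell^{-1/4}\mathbf 1(\ell<\ell_*),\qquad\pi(\ell_0)\le C\ell_0^{-90}.
\]
With $\infty$ in place of $\ell_*$ this gives $\pi(\ell)\to0$. Failures at scales above $\ell$ affect $B(0,30\ell)$ with probability $O(\ell^{-1/4})$, and (a) follows.

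For finite $\ell_*$ we get $\pi(\ell)\le C\exp(-c(\ell/\ell_*)^{1/7})$. This proves the last assertion of (b) when $R\ge\ell_0^8$. When $R<\ell_0^8$, all of $B(0,3R)$ is safe with probability at least $1-CR^2\ell_0^{-90}$.

A safe point outside $\Cl$ is surrounded by a $*$-circuit of bad boxes, whose diameter is at least $\ell_*/4$ by (T2). The probability of this is at most $CR^2e^{-c\ell_*}$. Genericity is treated as in Lemma \ref{le:tame}.
\end{proof}

\subsection{The growth of a front}
In this subsection and the next, lengths along trajectories are measured in radii. Put $\lambda=r^{1/1000}$ and $T_*=\ell_*^{0.97}$. The symbol $o(1)$ refers to $r\to0$ and is uniform in everything else.

In a simple ball each disk has at most one \emph{mate}, that is, another disk centered within distance $\lambda^{-100}$. A \emph{cluster} is a safe disk together with its mate, if any. All other centers are at distance at least $\lambda^{-100}$ from those of the cluster.

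Consider an interval $I$ of a fan whose rays leave a cluster. Number the following flights $1,2,\dots$ and rescale the parameter so that $\Theta$ is of order one on the first of them. Assume that $|I|=\sigma\le\lambda^{50}$. Assume also that on the concentric interval $3I$ the past word is constant, its sum $\K$ is at most $1/\sigma$, and the rays miss the mate of the disk they leave. This mate is ignored in $\delta_1$. Put $E_i=\max(1,Y_{i-1}/Y_1)$.

\begin{lemma}\label{le:grow}
Outside a fraction $o(1)$ of $I$,
\begin{equation}\label{thr}
\delta_i\ge\sigma\lambda^{-4}E_i^{-1/2}\qquad\text{for all $i$ such that }\log E_i\le T_* .
\end{equation}
\end{lemma}

\begin{proof}
For $T\le T_*$ let $\ell(T)$ be the least dyadic $\ell\ge\ell_0$ with $T+1\le\ell^{0.98}$. We have $Y_i\ge(1+2\tau_i)Y_{i-1}$, and (T1) bounds the length of the flights. So while $\log E_i<T+1$ the trajectory stays well inside the tame ball of radius $\ell(T)$ about the cluster. By \eqref{double}, $i\le\ell(T)^C$ there. It also follows that
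\begin{equation}\label{sumE}
\sum_{i:\ \log E_i\le T_*}E_i^{-1/2}\le\ell_0^C .
\end{equation}

\smallskip\noindent\emph{Step 1: the flights with $\log E_i<T_0=\lfloor\ell_0^{0.97}\rfloor$.} These lie in the simple ball. Call a flight long if it does not join two mates. Between two long flights the word alternates, so it has at most $\ell_0^C$ possible forms.

Cover a sector by rectangles at each dyadic distance. This shows that $\sum(1+\text{distance})^{-1}\le\ell_0^C$, the sum being over the centers and corners within reach of one flight. For the first flight the sector has opening $C\sigma$ and the distances are at least $\lambda^{-100}/2$. So the sum is then at most $\ell_0^C(\sigma+\lambda^{100})\le2\ell_0^C\lambda^{50}$.

Suppose that $k$ long flights precede flight $i$. Then $E_i\ge\lambda^{-100(k-1)^+}$. Also $Y^*$ is at least a constant times the product of their lengths, multiplied by one plus the distance to the critical center or corner. By Lemma \ref{le:crit}, the fraction of $I$ that violates \eqref{thr} in this range is at most
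\[
\sum_{k\ge0}\lambda^{-4}\,\lambda^{50(k-1)^+}\,\ell_0^{C(k+1)}\,\lambda^{50}.
\]
The exponents $C$ here, in \eqref{sumE} and in Lemma \ref{le:pass} below are absolute. We choose $\gamma$ so that $\ell_0^C\le\lambda^{-1/2}$ for all of them. The sum is then $o(1)$.

\smallskip\noindent\emph{Step 2: the later flights.} In the rest of the proof $C$ may depend on $\gamma$. Fix an integer $T\in[T_0,T_*]$ and put
\[
\ell=\ell(T),\qquad p=\ell^{100},\qquad t=\sigma\lambda^{-4}e^{-T/2}.
\]
Then $T\ge\ell^{0.96}$ and $1/r\le\ell^C$. Consider the rays that first violate \eqref{thr} at a flight $i$ with $T\le\log E_i<T+1$. For them $i\le n=\ell^C$, $\delta_i\le t$, and $\delta_k\ge t/2$ for $k<i$.

Let $j+1$ be the last flight before $i$ of length at least $1/(10p)$. By genericity the disks $a_{j+1},\dots,a_{i-1}$ alternate. We fix $i$ and $j$, for which there are at most $n^2$ choices. Put $\K=1/\sigma+\sum_{k=1}^j\Theta_k/\delta_k$, and let $K$ be a large power of $\ell$.

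Suppose first that $\K\le\Theta_j/(Kt)$. By Lemma \ref{le:dist} the ray is the center of an interval of length $cKt/\Theta_j$, contained in $3I$, with a constant word up to $a_j$ and comparable $\Theta_j$. There are at most $\ell^C$ choices for $a_{j+1},\dots,a_{i-1}$ and for the critical object. For the rays under consideration $Y^*\ge\Theta_j/(10p)$. By Lemma \ref{le:crit} they fill a fraction at most $\ell^C/K$ of the interval. A cover by intervals has a subcover of multiplicity two, up to an arbitrarily small set. So they fill a fraction at most $\ell^C/K$ of $I$. We choose $K$ so that this is at most $(n\ell)^{-2}$.

\smallskip\noindent\emph{Step 3: two small clearances.} Let $A$ be the set of the remaining rays, for which $\K>\Theta_j/(Kt)$. The term $1/\sigma$ is negligible here. So some $k\le j$ has $\Theta_k/\delta_k\ge\Theta_j/(2nKt)$, which implies
\[
\delta_k\le2nKt,\qquad\Theta_j\le4nK\Theta_k .
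\]
We have $k\ge2$, because $\delta_1\ge\sigma$. We fix $k$ as well.

Consider a stretch of collisions, at times $t_0<t_1<\dots$, during which $\Theta$ less than doubles. By \eqref{jac}, $\sum_u(t_u-t_0)\le\frac12$. If the stretch had more than $2s+2$ turns, the first $s$ would occur within time $1/s$, contrary to (T3). So the word $a_{k-1},\dots,a_{i-1}$ has at most $C\ell^{0.9}\log\ell$ turns. A word of given length is determined by its first two disks and by the positions and new disks of its turns. Hence our word belongs to a list of at most $\exp(C\ell^{0.9}\log^2\ell)\le e^{T/4}$ words.

Let $t'=\ell^Ct$. Let $\mathcal F$ be the set of all collisions in the ball which, when given the index $i-1$, have the following properties: the word $a_{k-1},\dots,a_{i-1}$ is in the list, $\delta_k\le t'$, $\tau_{j+1}\ge1/(20p)$, and the $i$-th ray is $t'$-critical for a center or corner in the ball. We claim that
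\begin{equation}\label{area}
\nu(\mathcal F)\le e^{T/4}\ell^Ct^2 .
\end{equation}
The collisions with $\cos\phi_k\le t'$ have measure at most $\ell^Ct^2$. In the other cases, flight $k$ has an end within $Cpt'$ of a corner, or it is tangent to a circle of radius in $[1,1+t']$ about a center. By invariance, $\nu$ is then bounded by an integral of fans or of tangent families, over a set of sources of total length $\ell^Ct$. Each family has $Y\ge1/(20p)$ after flight $j+1$. By Lemma \ref{le:crit}(b), it contributes an angle at most $\ell^Ct$ for each word. This proves \eqref{area}.

Now take a ray of $A$ and consider the backward fan from $q_{i-1}$, down to $a_1$. By \eqref{wr}, $\tilde\Theta\le Y_{i-1}/Y_u$ after its reflection at $q_u$. The flights before $i$ satisfy \eqref{thr}, so the sum $\K$ of this fan is at most $CnY_{i-1}/\sigma$. Rotate the direction at $q_{i-1}$ by at most $c\sigma/(nY_{i-1})$. By Lemma \ref{le:dist} the backward word is unchanged and $\tau_{j+1}$ changes by at most a factor two. The clearance $\delta_k$ changes by at most $\sigma/Y_{k-1}\le\delta_k$. The rotation is at most $\sigma e^{-T}$, so the $i$-th ray stays critical by Lemma \ref{le:crit}(a). All these collisions therefore belong to $\mathcal F$.

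The intervals of directions obtained from different rays of $A$ are disjoint. Indeed, two rays with the same $q_{i-1}$ have different words, by the proof of Lemma \ref{le:crit}(b). Since $\cos\phi_{i-1}\,ds=Y_{i-1}\,dx$, we obtain $\nu(\mathcal F)\ge c\sigma|A|/n$. By \eqref{area}, $|A|/\sigma\le\ell^Ce^{-3T/4}$.

It remains to sum over $i$, $j$, $k$ and $T$. Each $\ell$ corresponds to at most $\ell$ values of $T$, so the total is $O(1/\ell_0)=o(1)$.
\end{proof}

\subsection{A doubling inequality}
We work on the event $G_R$. Runs are $m$-runs with
\[
m=\lceil300\log R/\log(1/r)\rceil .
\]
Then $r^{m/30}\le R^{-10}$, and $c^{-m}\le CR^{1/100}$ for small $r$.

Let $\mathcal S$ be the set of the disks centered in $B(0,R)$. A \emph{path} is a finite piece of trajectory that begins and ends with a collision outside $\mathcal S$ and has all its other collisions in $\mathcal S$. A \emph{visit} is a maximal sequence of consecutive collisions of a path with one cluster contained in $\mathcal S$. Visits are measured by the $\nu$-measure of their first collision, averaged over the coins.

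Let a visit begin with the $j$-th collision of its path, and consider the fan from the initial point of the path. Let $\delta^-$ be the distance from the $j$-th flight to the disks other than $a_{j-1}$ and those of the cluster, truncated at $1$. Define the \emph{width of the past} $\omega^-$ by
\[
1/\omega^-=1/\delta^-+\K_{j-1}/Y_j .
\]
The \emph{width of the future} $\omega^+$ is defined in the same way on the reversed path.

A visit is \emph{exceptional} if, for some $k\ge1$, the $k$-th flight after it belongs to the path and has clearance less than $e^{-T_*/2}k^{-2}$. Let $X$ be the measure of these visits. By \eqref{lin}, and since $T_*\ge\log^{1.9}R$,
\begin{equation}\label{exc}
\EE X\le CR^2e^{-T_*/2}\le CR^{-10}.
\end{equation}

\begin{lemma}\label{le:pass}
Take a visit and put $\omega=\min(\omega^-,\lambda^{50})$. Its ray is an endpoint of an interval $I$ of the fan, made of visits with the same past word and comparable $\omega^-$, with the following properties.
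\begin{itemize}
\item[(a)] Outside a fraction $o(1)$ of $I$, the visits are exceptional or have $\omega^+\ge\omega/\lambda$.
\item[(b)] If $\omega=\lambda^{50}$, then with probability at least $c^m$ on $I$ the path ends or has a run within the next $Cm$ visits.
\end{itemize}
\end{lemma}

\begin{proof}
Rescale the parameter so that $Y_j=1$. Take $I$ of length $c\omega$, on the side where the ray moves towards the center of $a_j$. By Lemma \ref{le:dist} and the definition of $\omega^-$, all its rays have the same past word and reach the cluster, with $Y$ of order one and comparable $\omega^-$.

Inside the cluster the word alternates. Let $d$ be the distance between the mates, if there are two disks. Discard the rays that have a clearance less than $\lambda\omega$ during the visit. Discard also those that leave along a ray passing within $(1+d)\lambda\omega$ of the mate; in this case $Y^*\ge c(1+d)Y$. By Lemma \ref{le:crit} and \eqref{double}, the discarded rays have measure at most $\ell_0^C\lambda\omega=o(\omega)$.

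For the other rays \eqref{double} gives $\K\le\ell_0^C\Theta/(\lambda\omega)$ at the end of the visit. So each of them is the center of an interval that leaves the cluster with angular width of order $\sigma=\lambda^2\omega$ and satisfies the hypotheses of Lemma \ref{le:grow}. Apart from a fraction $o(1)$ of the rays, these intervals lie in $I$. We take a subcover of multiplicity two. If $\omega=\lambda^{50}$, then $\sigma=r^{0.052}$, and (b) follows from Lemma \ref{le:steer}.

For (a), use the numbering and the normalization of Lemma \ref{le:grow} on one of these intervals. Let $\tilde Y$ be the width of the reversed fan on its arrival at the cluster. The constant in \eqref{wr} is at most $C\tilde Y$. So $\tilde\Theta\le C\tilde Y/Y_k$ after the reflection at $q_k$, and
\[
\frac1{\omega^+}\le\frac1{\delta_1}+C\sum_{k\ge1}\frac1{Y_k\min(\delta_k,\delta_{k+1})}.
\]
Only flights of the path occur here. Suppose that \eqref{thr} holds. By \eqref{sumE} and $Y_1\ge c\lambda^{-100}$, the first term and the terms with $Y_k\le e^{T_*}Y_1$ add up to at most $C\lambda^4/\sigma$. On $G_R$, $Y$ doubles within $R^C$ collisions of the path. So if the visit is not exceptional, the other terms add up to at most $R^CT_*^3e^{-T_*/2}\le1$. Hence $1/\omega^+\le C\lambda^2/\omega+1\le\lambda/\omega$.
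\end{proof}

Thus, given the past, the future is likely to be the wider of the two, and given the future, the past is. The next proof plays these two statements against each other.

Let $A_n^-$ be the set of the visits that are preceded on their path by at least $n$ visits, with no run strictly between the $n$-th previous visit and the present one. Membership depends only on the past word and its coins. Define $A_n^+$ by time reversal. By invariance, $N(n):=\nu(A_n^-)=\nu(A_n^+)$.

\begin{proposition}\label{pr:doub}
We have $\EE\big[N(\lceil R^{1/2}\rceil);G_R\big]\le CR^{-4}$.
\end{proposition}

\begin{proof}
Looking at the middle visit gives $N(4n)\le\nu(A^-_{2n}\cap A^+_{2n})$. Every visit satisfies one of the conditions
\[
\omega^+\le\omega^-<\lambda^{50},\qquad\omega^-\ge\lambda^{50},
\]
or one of their time reversals. For each fan and each past word, cover the visits of $A^-_{2n}$ satisfying a given condition by intervals from Lemma \ref{le:pass}, with multiplicity two. These intervals lie in $A^-_{2n}$, and the density $\cos\phi_0$ is constant on them up to a bounded factor.

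By part (a), the first condition contributes at most $o(1)N(2n)+X$. By part (b), the second contributes at most $Cc^{-m}$ times the measure of the visits of $A^-_{2n}$ that are followed, within $Cm$ visits, by a run or by the end of the path. Each such visit is immediately preceded by $n$ visits of $A^-_n$, and each visit of $A^-_n$ is obtained in this way at most $Cm$ times. So that measure is at most $CmN(n)/n$. Altogether
\[
N(4n)\le\Big(o(1)+\frac{Cmc^{-m}}n\Big)N(n)+2X .
\]
For $n\ge R^{1/10}$, $R$ large and $r$ small, the factor is at most $4^{-20}$. We iterate from $R^{1/10}$ to $R^{1/2}$, using $\EE N(n)\le CR^2$ and \eqref{exc}.
\end{proof}

We need one more observation. By Lemma \ref{le:bar}(b), on $G_R$ a piece of a path of diameter $R/4$ contains more than $2R^{1/2}$ visits, unless it has a flight longer than $R^{1/3}$. The expected measure of such \emph{overlong} flights meeting $B(0,R)$ is at most $CR^2\exp(-R^{1/3}/2)\le CR^{-10}$.

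\subsection{Proof of Propositions \ref{pr:tail} and \ref{pr:early}}\label{sec:end}

For Proposition \ref{pr:tail} we may assume that $d$ is large, because the excursions have total measure at most $CW$. Put $R=d/10$. An excursion with $|e|>d$ meets a ball $B(y,R/2)$, with $y\in(R/2)\mathbb Z^2$ and $B(y,3R)\subset\Lambda$, and then leaves $B(y,R)$. There it coincides with a path of the whole plane.

If the translate of $G_R$ to $y$ fails, we bound the measure of these excursions by the flux through a circle, which is at most $CR$. If it holds, the excursion contains an overlong flight, or a stretch counted by $N(\lceil R^{1/2}\rceil)$, or a run. In the last case the run is spoiled, since there is no cut inside an excursion. There are at most $CW/R^2$ points $y$ per unit height. By Proposition \ref{pr:doub} and Lemma \ref{le:spoil}, the total is at most
\[
CWR^{-2}\big(R\cdot R^{-4}+R^{-4}\big)+CWR^{-10}\le CWd^{-4}.
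\]

We turn to Proposition \ref{pr:early}. Fix $\epsilon>0$. In regime (i), by (G) and Lemma \ref{le:tame}, there is $K_0$ such that the following holds with limiting probability at least $1-\epsilon$. Within time $K_0$ and $K_0$ collisions the trajectory begins a visit to a disk that is safe up to $\infty$, and later it leaves any fixed ball. In regime (ii), a trajectory that leaves $\Lambda$ is unbounded in the whole plane, up to an event of vanishing probability. By Lemma \ref{le:bar}(a), the same conclusion holds for the trajectories that leave $\Lambda$.

Take $R$ much larger than $K_0$, and center the construction of this section at the integer point nearest to the starting point. The law of the visit just found has density at most $CK_0$ with respect to $\nu$. We apply Proposition \ref{pr:doub} and the bound on overlong flights. Outside a further probability $CK_0R^{-2}$, there is a run within the next $\lceil R^{1/2}\rceil$ visits, inside the ball of radius $R$. Each run is reached in this way from at most $2R^{1/2}$ visits. By Lemma \ref{le:spoil} and its proof, outside a probability $CK_0R^{-9}$ the run is regular and not spoiled. In particular the trajectory is complete and has a cut on $\V$.

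For the cuts of a plane wave only the first block is different. Lemma \ref{le:dist} holds for the wave with the same proof, if we add the term $1/(|v_1|\min(\delta_1,\tau_1))$ to account for the motion of the starting point. This term is tight in both regimes, and $\zeta^{-m/10}\ge R$. So with probability tending to one as $R\to\infty$, the bounds defining a regular run hold for the wave up to a constant factor. Then \eqref{marks} shows again that the middle site is a cut, except with probability $C\zeta^{m/4}$.

Finally fix $R$ so that all these errors are less than $\epsilon$. Choose $K$ so that the trajectory leaves the ball of radius $2R$ within time $K$ and $K$ collisions, outside a limiting probability $\epsilon$. This is possible by (G) in regime (i), and by the unboundedness of the trajectory in regime (ii). \hfill$\Box$

\end{document}
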